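# Greedy Is Optimal for Estimating Matching Size in Near-Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** The size of a maximum matching can be estimated within a factor arbitrarily close to 1/2 in Õ(n) time, by simulating the greedy algorithm. We prove that this ratio is optimal. A (1/2+ε)-approximation requires $n^{1+\Omega(\varepsilon^{3/2})}$ queries, even on bipartite graphs with both adjacency matrix and adjacency list access. We also give a (1/2+ε)-approximation for general graphs in time $n^{1+O(\varepsilon)}$, improving the previous $n^{1+O(1/\log(1/\varepsilon))}$. The complexity of beating greedy by ε is therefore $n^{1+\varepsilon^{\Theta(1)}}$.

## 1. Introduction

Let μ = μ(G) be the maximum matching size of an n-vertex graph of maximum degree Δ. A *pair query* asks whether two vertices are adjacent. A *list query* asks for the degree or the i-th neighbor of a vertex. An *(a,b)-estimate* is a number in [aμ−b, μ].

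Algorithms are randomized and adaptive, and succeed with probability 2/3. We fix ε and let n grow. The notation Õ hides polylogarithmic factors and factors depending on ε. Constants in exponents are absolute.

### Previous results

Behnezhad [B21] gave Õ(n)-time algorithms for a (1/2−ε, 0)-estimate with list queries and a (1/2, εn)-estimate with pair queries. Behnezhad, Roghani, Rubinstein and Saberi [BRRS23] obtained ratio $1/2+2^{-O(1/\delta)}$ in time $n^{1+\delta}$. Mahabadi, Roghani and Tarnawski [MRT25] obtained ratio 0.5109 in time $\tilde O(n^{1.5})$.

Near ratio 1, a (1, εn)-estimate is possible in time $n^{2-\Omega_\varepsilon(1)}$ [BKS23], and with $\Delta^{O(1/\varepsilon)}$ list queries on bipartite graphs [CR26]. The exponent of n must tend to 2 as ε→0. This was proved for list queries in [BRR24], and for pair queries by Azarmehr, Behnezhad, Roghani and Rubinstein [ABRR25], whose paper is our starting point. Beating 2/3 requires $n^{1.2-o(1)}$ list queries [BRR23a].

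To our knowledge, no $n^{1+\Omega(1)}$ lower bound was known in either model for any ratio up to 2/3, except against non-adaptive algorithms [S26]. The best ratio achievable in near-linear time was thus open.

### New results

**Theorem 1.** There is an absolute constant c>0 such that, for every ε∈(0,1/2) and all large n, computing a (1/2+ε, εn/10)-estimate on n-vertex bipartite graphs requires $n^{1+c\varepsilon^{3/2}}$ queries. This holds even if both pair and list queries are allowed.

**Theorem 2.** There are absolute constants C, ε₀>0 such that, for every ε≤ε₀, one can compute on arbitrary graphs:

- a (1/2+ε, 0)-estimate in time $\tilde O(n+\Delta^{1+C\varepsilon})$ with list queries;
- a (1/2+ε, n/log n)-estimate in time $\tilde O(n^{1+C\varepsilon})$ with pair queries.

Theorem 1 and [B21] show that 1/2 is the exact threshold for $n^{1+o(1)}$ time in both models. The exact power of ε in the exponent lies between 1 and 3/2, and we leave it open. Section 5 gives consequences for vertex cover and earth mover's distance.

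### Ideas and credit

The lower bound uses Markov chains in which two trajectories can be coupled to meet, although their endpoints have very different distributions. Hirscher and Martinsson [HM15] found the extremal constant 1/2 for this phenomenon. Assadi, Jiang and Xiang [AJX26] used gambler's-ruin walks, paired by their extremes and aligned by random delays, to prove that greedy is optimal in single-pass semi-streaming. Our Lemma 4 is a variant of these constructions.

A single-pass bound does not apply to adaptive queries. Our main step, Theorem 3, turns any such chain into a polynomial query lower bound. It uses the pseudo edges of [ABRR25] and a version of the delusive vertices of [BRR23b]. Lemma 5 then gives a much shorter chain, which yields the exponent 3/2.

The algorithm runs random greedy on copies of the vertices. It favors some edges, as [BRRS23] does, and its degree-sum rule resembles that of [BS15].

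Notation introduced within Sections 3, 4 and 6 is local to each section.

## 2. Gadgets

A *gadget* of length T≥2 consists of a Markov chain and two initial distributions. The chain has finite state sets Z₁,…,Z_T, with Z_T={−1,+1}, and transition matrices P₂,…,P_T. Let α and β be the two resulting laws of the trajectory ω=(ω₁,…,ω_T).

Trajectories ω and ω′ *meet* if ω_t=ω′_t for some t. A *cover* is a pair (A,B) such that no trajectory in supp α∖A meets one in supp β∖B. Define

$$\mathrm{val}=\min_{\text{covers}}\big(\alpha(A)+\beta(B)\big),\qquad \mathrm{cost}=\alpha(\omega_T=+1)+\beta(\omega_T=-1).$$

A trajectory may *start* at a time s>1. Formally, it waits until then in states that are private to its side (α or β) and to s.

**Theorem 3 (transfer).** Fix a gadget of length T and ξ>0. There are distributions YES and NO on bipartite graphs with n vertices per side such that:

1. With probability 1−o(1), μ ≥ (val−ξ)n in YES and μ ≤ (cost+ξ)n in NO.
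2. Every algorithm making at most $n^{1+1/(8T)}$ pair queries distinguishes them with advantage o(1).

The following simple gadget already suffices to prove that 1/2 is the threshold.

**Lemma 4.** For every ξ∈(0,1) there is a gadget of length O(ξ⁻³) with cost ≤ 1/2+ξ and val ≥ 1−ξ.

*Proof.* Put K=4k−1 and S=K³. Let X and Y be simple random walks on {0,…,K}, absorbed at the ends, with X₀=k and Y₀=K−k. The laws α and β run X and Y respectively, starting at a uniform time in {1,…,S}. At time T=2S+1, state z moves to +1 with probability z/K and otherwise to −1. The cost is 2k/K=1/2+1/(2K).

For 0≤a<K, the gambler's-ruin formula gives

$$\Pr[\max X>a]+\Pr[\min Y\le a]=\min\Big(1,\frac{k}{a+1}\Big)+\min\Big(1,\frac{k}{K-a}\Big)\ge1,$$

because (a+1)+(K−a)=4k. So we can couple the complete walks with min Y ≤ max X. Since X₀≤Y₀, their ranges intersect. Thus $X_\sigma=Y_{\sigma'}$ for some times σ, σ′ no later than absorption, each of mean at most K².

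Start X at an independent uniform time s, and start Y at time s+σ−σ′ modulo S. This is a coupling of α and β. The trajectories meet unless the sum wraps around or σ>S, which has probability O(1/K). Every cover therefore has weight at least 1−O(1/K). Take K=Θ(1/ξ). ∎

Section 4 proves the following.

**Lemma 5.** For every ξ∈(0,1) there is a gadget of length $O(\xi^{-3/2})$ with cost = 1/5 and val ≥ 2/5−ξ.

## 3. Proof of the transfer theorem

Constants in this section may depend on the gadget and on ξ. Set

$$\eta=\frac{\xi}{3T},\quad \lambda=n^{1/(4T)},\quad d_t=\lambda^{T+1-t},\quad \theta_t=\frac{\log n}{d_t},\quad Q=n\sqrt\lambda.$$

Each vertex will carry a trajectory. Edges of level t join trajectories that agree from time t onward, and give degrees of order d_t. In YES, a θ_t fraction of these edges require agreement only at time t. To notice one of them, the algorithm must learn coordinate t+1 at both ends. We show that it learns this coordinate at only O(Qd_{t+1}/n)=o(1/θ_t) vertices in expectation.

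### 3.1 The distributions

Every vertex u gets an independent *label* x(u)=(x₁,…,x_T). To generate it, run the chain, using α on the left and β on the right. At each time, independently with probability η, the label is *erased*: that coordinate and all later ones become ⊥.

For a left label x and a right label y, define

$$W_t(x,y)=\mathbf 1[x_t=y_t\ne\bot]\prod_{\substack{s>t\\ x_s\neq\bot,\ y_s\ne\bot}}\frac{\mathbf 1[x_s=y_s]}{P_s(x_{s-1},x_s)}.$$

Let W′_t(x,y)=**1**[x_t=y_t] if neither label contains ⊥, and let W′_t=W_t otherwise. Put D_t=W′_t−W_t. Let M≥1 be a constant bounding all the W_t.

Independently of the labels and of other pairs, each left–right pair receives *level* t with probability d_t/n, for t=1,…,T. With the remaining probability it has no level and is a non-edge. Given the labels, a pair of level t is independently an edge with probability

$$W_t/M\quad\text{in NO},\qquad\big((1-\theta_t)W_t+\theta_tW'_t\big)/M\quad\text{in YES}.$$

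**Proof of part 1.** In NO, every edge between unerased labels has x_T=y_T. So the following vertices form a vertex cover: the erased vertices, the left vertices ending at +1, and the right vertices ending at −1. With probability 1−o(1), there are at most (cost+2ηT+o(1))n of them.

In YES, let L_ω and R_{ω′} be the classes of vertices with unerased labels ω and ω′. With probability 1−o(1), we have $|L_\omega|=((1-\eta)^T\alpha(\omega)+o(1))n$ for all ω, and similarly on the right.

If ω and ω′ meet, every pair in L_ω×R_{ω′} is independently an edge with probability at least (log n)/(Mn). Take a union bound over at most 4ⁿ pairs of subsets. With probability 1−o(1), any subsets of these two classes of size $n/\log^{1/3}n$ span an edge.

Every vertex cover thus contains all but o(n) vertices of L_ω or of R_{ω′}. The classes that it nearly contains form a cover of the gadget. By Kőnig's theorem, μ ≥ ((1−ηT)val−o(1))n. Since val≤1, part 1 follows. ∎

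### 3.2 Two identities

Let $W_t^{<s}$ be the expression for W_t with the product restricted to times below s. The following facts hold, also with the roles of x and y exchanged.

**(F1)** For s>t, we have $\mathbb E[W_t\mid x,y_{<s}]=W_t^{<s}$. Moreover, $W_t=W_t^{<s}$ if x_s=⊥ or y_s=⊥.

The second assertion is immediate. For the first, average over y_T,…,y_s in turn. Consider the factor at time r when the preceding product is nonzero. It equals 1 if x_r=⊥ or y_{r−1}=⊥. Otherwise x_{r−1}=y_{r−1}, and its mean is η+(1−η)=1.

**(F2)** D_t vanishes if t=T or if either label contains ⊥. Moreover, $\mathbb E[D_t\mid x,y_{\le t}]=0$.

For the last assertion, we may assume that x is unerased and x_t=y_t. Restricted to unerased y, both W_t and W′_t then have conditional mean $(1-\eta)^{T-t}$.

### 3.3 A more generous oracle

We may assume that the algorithm is deterministic and queries only distinct left–right pairs. We give it extra information and show that its entire transcript has almost the same law in YES and NO.

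A *link* is a queried pair that has a level, whether or not it is an edge. Let F be the graph of links on all 2n vertices. Let R_s be the set of vertices whose first s coordinates have been disclosed. A vertex of R_s is *s-live* if its coordinate s is not ⊥, and *s-dead* otherwise.

The oracle maintains the following invariant.

**(I)** F is a forest. Every link of level t has both ends in R_t. For each s, every component of F−R_s has at most one link to an s-live vertex.

The procedure **Reveal(u,s)** does nothing if s=0. Otherwise it repeats these steps while u∉R_s:

1. Let C be the component of u in F−R_s. If C has a link to an s-live vertex, let w be the end of that link in C. Otherwise let w=u.
2. Call Reveal(w,s−1), and then disclose x_s(w).

Each disclosure preserves (I), because the only possible s-live neighbor of a component of C−w is w.

On a query uv, the oracle announces the level, if there is one. If there is a level t and both u and v already have links, it *aborts*. If there is a level t and it does not abort, it calls Reveal(u,t) and Reveal(v,t), announces whether uv is an edge, and adds uv to F. This preserves (I), since one endpoint is a new leaf in R_t∖R_{t+1}.

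Aborts are unlikely. The level of a new query is independent of the past, and the expected number of links is at most $2Qd_1/n\le2n^{5/16}$. So with probability 1−o(1) there are at most $n^{1/3}$ links. While this holds, only $O(n^{2/3})$ queries can join two vertices that have links. The probability that any of these has a level is $O(n^{2/3}d_1/n)=o(1)$.

For a link e of level t, let f_e=W_t/M if e was announced to be an edge, and f_e=1−W_t/M otherwise. For any partial transcript τ without an abort,

$$\Pr_{\rm NO}[\tau]=C_\tau\,\mathbb E\Big[\mathbf 1_\tau\prod_{e\in F}f_e\Big].\tag{1}$$

The expectation is over independent labels, and **1**_τ indicates agreement with the disclosed coordinates. The constant C_τ is the probability of the announced levels. The posterior law of the labels is their prior weighted by the bracketed expression.

In YES the same formula holds, with the same C_τ and with factors

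$$f'_e=f_e\pm\theta_tD_t/M\ \ge\ (1-\theta_t)f_e.\tag{2}$$

For a component C of F−R_s, let C⁺ be C together with its link to an s-live vertex, if there is one. Root C⁺ at that live vertex. If there is none, root it at any chosen vertex of C.

**Lemma 6 (pruning).** Let b∈C, and let B consist of b and its descendants. Take the product of f_e over the links touching B, except the link from b to its parent. Fix all label coordinates consistently with τ, other than the coordinates ≥s in B∖{b}, and average the product over those. The result does not depend on the coordinates ≥s of b.

*Proof.* All these links have level below s, and none of the averaged coordinates has been disclosed. By (F1), a link to an s-dead vertex contributes a factor involving only coordinates below s. Now average over the vertices of B∖{b}, from the leaves upward. By (F1), each step replaces the factor of a parent link by one involving only coordinates below s. ∎

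### 3.4 Few links are exposed

**Lemma 7.** In NO, every disclosed coordinate equals ⊥ with probability at least η, conditioned on the preceding transcript.

*Proof.* Suppose x_s(w) is about to be disclosed. If x_{s−1}(w)=⊥, there is nothing to prove. Otherwise apply Lemma 6 with b=w and B=C. This is possible because w is the only child of the root, or can itself be chosen as the root.

Condition further on all coordinates except the coordinates ≥s in C. The posterior of x_{≥s}(w) is then its prior, weighted by the factor of its parent link if there is one. By (F1), on the event x_s(w)=⊥ that factor equals its prior mean. So this event keeps its prior probability η. ∎

Once an iteration of Reveal(u,s) discloses ⊥, at most one more iteration follows, because u's component no longer has a live neighbor. Each call therefore makes at most 1+1/η iterations in conditional expectation.

Let I_s count the iterations of all calls with parameter s, and put I_{T+1}=0. Each link of level s causes two such calls. Each iteration with parameter s+1 causes one. Hence, in NO,

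$$\mathbb E I_s\le(1+1/\eta)\big(2Qd_s/n+\mathbb E I_{s+1}\big),\qquad\text{so}\qquad \mathbb E I_s=O(Qd_s/n).$$

Call a link of level t<T *exposed* if both its ends are (t+1)-live. A link is not exposed when it is created. By (I), each iteration with parameter t+1 exposes at most one link. Let Γ be the sum over exposed links of θ_t, where t is the link's level. Then

$$\mathbb E_{\rm NO}\,\Gamma\le\sum_{t<T}\theta_t\,\mathbb E I_{t+1}=O\Big(\frac{Q\log n}{n\lambda}\Big)=o(1).\tag{3}$$

### 3.5 Unexposed links reveal nothing

**Lemma 8.** Every complete transcript τ without an abort satisfies $\Pr_{\rm YES}[\tau]\ge(1-\Gamma(\tau))\Pr_{\rm NO}[\tau]$.

*Proof.* In the YES version of (1), apply the inequality in (2) to every exposed link. The resulting constant factor is at least 1−Γ. Expand the other factors as f_e±θ_tD_t/M. Each term of the expansion chooses a set S of unexposed links to contribute their D-factors. The term S=∅ gives (1). We show that every other term vanishes.

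Let t be the least level in S, and put s=t+1. By (F2), we may assume that t<T and that no link of S has an s-dead end.

A level-t link in S is unexposed, so it has an end in some component C of F−R_s. By (I), every link touching C has level at most t. Hence all links of S touching C have level exactly t, and they lie in C⁺.

Among them choose a link e whose lower end b is deepest. No other link of S touches b or its descendants. After the averaging in Lemma 6, the coordinates ≥s of b occur only in the factor D_t of e. By (F2), averaging over these coordinates gives zero. ∎

By (3) and Markov's inequality, a NO transcript has no abort and has Γ=o(1) with probability 1−o(1). Lemma 8 now shows that the two transcript laws have total variation distance o(1). This proves Theorem 3. ∎

## 4. A short gadget: proof of Lemma 5

All constants in this section are absolute. We use a martingale on [−1,1] that takes small steps only near 0, and we bound all covers by an energy argument.

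### The chain

Let k≥2 be a power of two. For |x|≤2k−1, put

$$z(x)=\begin{cases}x/k^2,&|x|\le k,\\ \operatorname{sign}(x)/(2k-|x|),&|x|\ge k.\end{cases}$$

The *even grid* E_k consists of the points z(x) with x∈ℤ. The *odd grid* O_k consists of the points with x∈ℤ+1/2, together with ±1. Their interior points alternate. The lowest points of their union are −1, −2/3 and −1/2.

For an interior point z of the union, let h⁻ and h⁺ be the two adjacent gaps, and put m(z)=1/h⁻+1/h⁺. Both gaps are Θ(max(z²,k⁻²)). There are O(k) points, so

$$\sum m(z)=O(k^3),\qquad\sum m(z)z^2=O(k).\tag{4}$$

A *step to* a grid leaves z in place if z is in that grid. Otherwise it moves z to one of its two neighbors in the grid, preserving the mean. The points ±1 are absorbing.

Fix a large power of two K. The chain has phases k=K, K/2, …, 2. Phase k consists of a step to E_k followed by ⌈C₂k³⌉ *rounds*. Each round is a step to O_k and then a step to E_k. A final step goes to {−1,+1}. Thus T=O(K³).

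Round j of phase k has weight $b=(1-\kappa)^{j-1}$, where κ=c₀/k³. The constants c₀ and C₂ are chosen below. At the round's odd-grid time, α-mass 3b starts at −2/3 and β-mass 3b starts at 2/3. Each ends at the far endpoint with probability 1/6, so the round contributes b to the cost.

The weights in phase k sum to S_k=Θ(k³). Let S=ΣS_k. Finally, give α a constant trajectory at −1 and β a constant trajectory at +1, each of mass 2S.

Each side now has mass 5S, and the cost is S. We show that every cover has weight at least 2S−O(K). Dividing by 5S and taking $K=\Theta(\xi^{-1/2})$ then proves the lemma.

### Setup

Fix a cover (A,B). We may assume that it contains neither of the two constant trajectories. Let U be the set of time–state pairs visited by trajectories in supp α∖A.

For z in the grid of time t, let F_t(z) be the probability that the chain started at (t,z) always stays in U. Let G_t(z) be the probability that it always avoids U. These functions have three properties:

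- F_tG_t=0.
- F_t(−1)=G_t(1)=1.
- Each is at most its own mean after one step.

For a function f on a grid, let ‖f‖² be the sum of m(z)f(z)² over the interior points of that grid. Let

$$\mathcal E(f)=\sum\frac{(f(z')-f(z))^2}{z'-z},$$

where the sum is over consecutive points z<z′ of that grid. Put H_t=‖F_t‖²+‖G_t‖² and ℰ_t=ℰ(F_t)+ℰ(G_t).

### Step 1: one round

Call the three times of a round 0, 1, 2. Every α-trajectory leaving U is in A, and every β-trajectory visiting U is in B. So the trajectories starting in this round contribute at least bu to the cover, where

$$u=3(1-F_1(-2/3))+3(1-G_1(2/3)).$$

We claim that

$$2u\ge\mathcal E_1+\mathcal E_2+H_0-H_2.\tag{5}$$

Suppose z steps to z⁻ or z⁺, and let $\bar f$ be the mean of f after the step. Then

$$\frac{f(z^-)^2}{h^-}+\frac{f(z^+)^2}{h^+}=m(z)\bar f^{\,2}+\frac{(f(z^+)-f(z^-))^2}{z^+-z^-}.$$

Sum this identity over the interior odd points, with f=F₂. This gives

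$$\|F_2\|^2+3\ge\|F_1\|^2+\mathcal E(F_2).$$

Next sum it over the interior even points, with f=F₁. Writing p=F₁(−2/3) and q=F₁(2/3), we get

$$\|F_1\|^2-3p^2-3q^2\ge\|F_0\|^2+\mathcal E(F_1)-3(1-p)^2-3q^2.$$

Together these give 6(1−p) ≥ ℰ(F₁)+ℰ(F₂)+‖F₀‖²−‖F₂‖². Adding the symmetric inequality for G proves (5).

### Step 2: the energy at one time

We claim that, if c₀ is small enough, then throughout phase k,

$$\mathcal E_t\ge2-7/k^2+\kappa H_t.\tag{6}$$

Drop the index t on F and G. Let a′ be the first grid point where F vanishes, and let a be its predecessor. Then G(a)=0. Put r=max(|a|,|a′|) and

$$f(z)=\frac{(a'-z)_+}{1+a'},\qquad g(z)=\frac{(z-a)_+}{1-a}.$$

The function F−f vanishes at −1 and a′. The function G−g vanishes at a and 1. So the cross terms cancel, and

$$\mathcal E_t=\frac1{1+a'}+\frac1{1-a}+\mathcal E(F-f)+\mathcal E(G-g).$$

The first two terms sum to at least 2+r²/2−6/k². There are three cases.

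- If a′≤−1/k, write a=−1/y with y≥1. Then a′≤−1/(y+1), so the sum is at least (y+1)/y+y/(y+1) ≥ 2+r²/2.
- The case a≥1/k is symmetric.
- Otherwise r≤2/k and a′−a≤4/k². The sum is at least 4/(2+a′−a) ≥ 2−4/k².

Therefore X:=ℰ_t−2+7/k² satisfies

$$X\ge r^2/2+k^{-2}+\mathcal E(F-f)+\mathcal E(G-g).$$

By Cauchy–Schwarz, (F−f)² ≤ 2ℰ(F−f) pointwise. Also f(z)≤2(r+|z|): this follows from the definition when r≤1/2, and from f≤1 otherwise. The same bounds hold for G and g. Hence F(z)²+G(z)²=O(X+z²). By (4), H_t=O(k³X+k)=O(k³X). This proves (6).

### Step 3: summing

By (5) and (6), every round satisfies 2u ≥ 4−14/k²+H₀−(1−κ)H₂. Multiply by the round weights and sum over phase k. The H-terms telescope, giving

$$2\sum bu\ \ge\ (4-14/k^2)S_k+H^{(k)}_{\rm start}-e^{-c_0C_2}H^{(k)}_{\rm end}.\tag{7}$$

For k≥4, consider the step from E_k to E_{k/2}. Interior points go to interior points, since both grids have extreme interior points ±1/2. The two grids have comparable local spacing. So each new point can be reached from O(1) old points, all with comparable m. By Jensen's inequality, $H^{(k)}_{\rm end}\le C_1H^{(k/2)}_{\rm start}$ for an absolute constant C₁.

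Choose C₂ with $e^{-c_0C_2}\le1/C_1$, and sum (7) over the phases. Since $H^{(2)}_{\rm end}=O(1)$, twice the weight of the cover is at least 4S−O(Σk)=4S−O(K). ∎

## 5. Proof of Theorem 1, and consequences

We first reduce list queries to pair queries. Let G have sides L and R of size n, and fix an integer m. Build a graph G′ with left vertices u_{ij} and u_i, and right vertices v_{ij} and v_j, for u∈L, v∈R and i,j∈[m]. For every u, v, i, j:

- if uv is an edge of G, add the edges u_{ij}v_{ij} and u_iv_j;
- otherwise, add the edges u_{ij}v_j and u_iv_{ij}.

The graph G′ is simple and bipartite, and its degrees do not depend on G. Index the list of u_{ij} by v and the list of u_i by (j,v), and symmetrically on the right. Then every pair or list query to G′ can be answered with at most one pair query to G.

The graph G′ has N=2(m²+m)n vertices. Deleting the 2mn singly indexed vertices leaves m² disjoint copies of G, so

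$$m^2\mu(G)\le\mu(G')\le m^2\mu(G)+2mn.$$

Apply Theorem 3 to Lemma 5, with ξ and 1/m equal to small constant multiples of ε. With probability 1−o(1),

$$\mu(G')\ge(1/5-\varepsilon/20)N\ \text{ in YES},\qquad\mu(G')\le(1/10+\varepsilon/20)N\ \text{ in NO}.$$

A (1/2+ε, εN/10)-estimate separates these cases. It therefore needs more than $n^{1+1/(8T)}\ge N^{1+1/(9T)}$ queries, where $T=O(\varepsilon^{-3/2})$. Adding O(m²) isolated vertices handles all large N. ∎

**Corollary 9.**

1. Estimating minimum vertex cover size in bipartite graphs within a factor 2−ε requires $n^{1+\Omega(\varepsilon^{3/2})}$ queries.
2. Estimating the earth mover's distance between uniform distributions on two n-point subsets of a metric space within a factor 2−ε requires $n^{1+\Omega(\varepsilon^3)}$ distance queries.

*Proof.* Part 1 follows from the same instances by Kőnig's theorem.

For part 2, apply Theorem 3 to Lemma 4. Use distance 1 on edges, 3 on other left–right pairs, and 2 within a side. This is a metric. The earth mover's distance between the sides is 3−2μ/n, which is at most 1+O(ξ) in YES and at least 2−O(ξ) in NO. ∎

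## 6. The algorithm: proof of Theorem 2

Let K be the largest multiple of 32 with 1/(4K²)≥ε. Put

$$T=\lfloor K^2/4096\rfloor-3=\Omega(1/\varepsilon),\qquad\lambda=\Delta^{1/T},\qquad\xi=\frac1{60K^2},\qquad\theta=\frac{\xi^2}{6K}.$$

With list queries, we first read all degrees, compute Δ and discard isolated vertices. With pair queries, we use n in place of Δ. We choose a large constant ρ and then a small constant ζ, both depending only on K. Implicit multiplicative constants below may depend on K.

### 6.1 The process

Give each vertex v copies (v,0),…,(v,K−1). For each edge uv and each i,j with i+j≤K, create the *pair* {(u,i),(v,j)}. Its *slack* is K−1−i−j, which is at least −1. The pair is *fast* if its slack is positive, and *slow* otherwise.

Every pair has an independent Poisson clock on [0,2θ]:

- A fast pair has rate $\rho^{-i-j}$.
- A slow pair has rate $\rho^{-i-j}\zeta/\lambda$ until time θ, and rate $\rho^{-i-j}\zeta$ afterwards.

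All rates are at most 1. After time θ they are at least $r_0=\zeta\rho^{-K}$.

When a clock rings and both its copies are free, we insert the pair into a matching M. Since G has a vertex cover of size 2μ, we always have |M|≤2Kμ.

Let a_v be the least index of a free copy of v, or K if there is none. An edge uv is *open* if a_u,a_v<K and a_u+a_v≤K. An insertion on uv is *in order* if it uses the indices (a_u,a_v).

Let L be the graph of edges that are open at time 2θ. For e∈L, let w(e)∈[1,K] be the number of successive in-order insertions on e needed to close it. Let ν be the maximum w-weight of a matching in L.

### 6.2 The approximation ratio

**Lemma 10.** $\mathbb E[|M|+\nu]\ge\big(\tfrac12+\tfrac1{3K^2}\big)K\mu$.

*Proof.* Cut [0,2θ] into T+2 *windows* at the times $\theta\lambda^{k-T}$, for 0≤k≤T. Call an insertion *irregular* if it is out of order, or if it is slow and its edge had a_u+a_v≤K−2 at the start of the window. Let J be the number of irregular insertions.

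*Irregular insertions are rare.* On an open edge, the total rate of out-of-order insertions is at most (1−1/ρ)⁻²−1 ≤ 3/ρ times the in-order rate. Their expected number is therefore at most 6Kμ/ρ.

Let A(t) count the edges with a_u+a_v≤K−2 at time t. Each such edge has had a free fast pair at all earlier times. Hence $t\rho^{-K}\mathbb EA(t)\le\mathbb E|M|\le2K\mu$.

In a window starting at t>0, each slow clock rings at most ζt times in expectation. So the window has at most $2K^3\rho^K\zeta\mu$ expected irregular insertions of the second kind. The first window has length θ/Δ, and G has at most 2μΔ edges, so that window has at most 2K²ζμ. We can thus choose ρ and ζ so that E J≤μ/100.

*Completing the process.* Fix a maximum matching M* of G. Close all its open edges by in-order insertions, making all fast insertions first. Regard the remaining slow insertions as one more window. There is at most one on each edge, so they are regular.

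There are now T+3≤K²/4096 windows. Let P≤|M|+ν be the final number of pairs, and let Φ be their total slack.

*The total slack is large.* At any moment, the current total slack is at most Φ+P. It equals the sum of (K−1)/2−i over the matched copies (v,i). The copies of v with i<a_v contribute a_v(K−a_v)/2. There are at most 2J other matched copies, and each contributes at least −K/2. So at all times,

$$\sum_v a_v(K-a_v)\le2(\Phi+P+KJ).\tag{8}$$

Let S count the regular slow insertions. Charge each to one of its copies (u,i) with i≥K/2. By regularity, a_u∈{i−1,i} at the start of the window. So a vertex is charged at most twice per window. We bound the charges in two groups.

- A charged vertex has at least K/2 matched copies, so there are at most 4P/K charged vertices. Hence there are at most P/8 charges with i≥31K/32.
- Every other charge goes to a vertex with a_u(K−a_u)≥K²/128 at the start of the window. By (8), each window has at most 512(Φ+P+KJ)/K² such charges.

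Thus S ≤ P/8+(Φ+P+KJ)/8. There are at most S+J slow insertions, so Φ≥P−2(S+J). Combining the two inequalities gives

$$\Phi\ge\tfrac25(P-KJ).\tag{9}$$

*Slack improves the ratio.* Give each matched copy (v,i) the positive price

$$1-\frac4{K^2}\Big(\frac{K-1}2-i\Big).$$

The total price is 2P−4Φ/K². The first a copies of a vertex have total price a−2a(K−a)/K². This is at least a−1/2, and it equals K when a=K.

Every edge uv of M* is closed. So either one endpoint has a=K, or a_u+a_v≥K+1. In both cases its endpoints have total price at least K. By (9),

$$K\mu\le2P-\frac{4\Phi}{K^2}\le\Big(2-\frac8{5K^2}\Big)P+\frac{8J}{5K}.$$

Taking expectations and using E J≤μ/100 proves the lemma. ∎

**Lemma 11.** For any matching N of L, possibly depending on the clocks, E[|M|+w(N)] ≤ (1+ξ)Kμ.

*Proof.* Let x_e be the expected number of pairs of M on e, divided by K. Let z_e=E[w(e)**1**[e∈N]]/K. Then x+z is a fractional matching of G, with x_e≤2θK and z_e≤Pr[e∈N].

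Consider a set of 2r+1 vertices. If r≥1/ξ, the mass inside it is at most r+1/2 ≤ (1+ξ)r. If 1≤r<1/ξ, the z-mass inside it is at most r, and the x-mass is at most r(2r+1)·2θK ≤ ξr. By Edmonds' matching polytope theorem, (x+z)/(1+ξ) is a convex combination of matchings. ∎

Every edge of L has a free pair throughout (θ,2θ], so E|L|≤2Kμ/(r₀θ). Obtain L′ by deleting the vertices whose degree in L exceeds D. For a large enough constant D, this reduces Eν by at most ξKμ.

We use the following theorem of Even, Medina and Ron [EMR15]. For fixed maximum degree, weight ratio and ξ>0, a deterministic distributed algorithm finds a (1−ξ)-approximate maximum weight matching in O(log\* n) rounds.

Let N be its output on L′, and put V=E[|M|+w(N)]/K. Lemmas 10 and 11 give

$$\Big(\frac12+\frac1{3K^2}-2\xi\Big)\mu\le V\le(1+\xi)\mu.\tag{10}$$

It remains to estimate V.

### 6.3 Local simulation

Let b_v=deg(v) for list queries, and b_v=n for pair queries. Put B=Σb_v. For a copy x of v, write b_x=b_v. Let r_{xy} be the current rate of the pair xy, or zero if there is no such pair.

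The standard recursion **Free(x,t)** decides whether x is free just before time t. It scans the rings at x before t in increasing order. For a ring on xy at time s, it calls Free(y,s). If y was free, it stops and reports that x is matched. If no ring stops it, it reports that x is free.

We generate the clocks lazily, in the manner of [B21]. Each copy x stores a time h(x) up to which all its rings are known. To advance h(x), draw proposals from a Poisson process of rate Kb_x.

- With list queries, a proposal picks a uniform copy y of a uniform neighbor.
- With pair queries, it picks a uniform copy y of a uniform vertex and tests adjacency.

A proposal later than h(y) is kept with probability r_{xy} and stored at both copies. Other proposals are discarded. We advance h(x) only to the next ring or to the call's time limit. Every part of every clock is generated at most once, so the distribution is correct.

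Charge a call at x one unit, plus Kb_x times the length of the time interval it scans. The expected running time is Õ(1) times the expected charge. Let N_t(x) be the total charge of Free(x,t), including recursive calls. Define

$$\Psi_t=\sum_{x\text{ free}}\ \sum_y r_{xy}N_t(y).$$

The next lemma is a weighted form of the query bound in [B21]. Its proof is a potential argument in the spirit of [DMM24].

**Lemma 12.** Both $\mathbb E\Psi_{2\theta}$ and $\mathbb E\sum_xN_{2\theta}(x)$ are O(λB).

*Proof.* Put $d(x)=\sum_{y\text{ free}}r_{xy}$ and $s(x)=\sum_yr_{xy}N_t(y)$. While x is free, N_t(x) grows at expected rate Kb_x+s(x). Afterwards it is constant. Each unit of growth raises Ψ by at most d(x).

On the other hand, x becomes matched at rate d(x), and this removes s(x) from Ψ. So the drift of Ψ is at most

$$\sum_{x\text{ free}}\big[(Kb_x+s(x))d(x)-d(x)s(x)\big]=\sum_{x\text{ free}}Kb_x\,d(x).$$

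The expected integral of d(x) while x is free is the probability that x becomes matched. The expected integral of this bound on the drift is therefore at most K²B.

Initially Ψ₀≤K²B. The change of rates at time θ multiplies Ψ by at most λ. Hence EΨ_t≤3λK²B for all t. Finally, ΣN_t(x) starts at no more than KB and has drift at most K²B+Ψ_t. ∎

To *inspect* v, call Free(x,2θ) for each copy x of v. Then read the adjacency list or matrix row of v, and call Free(y,2θ) for every pair xy with x free. This finds the matched copies of v and its edges in L. The total charge of inspecting all vertices is at most

$$\sum_xN_{2\theta}(x)+O(B)+\Psi_{2\theta}/r_0,$$

which has expectation O(λB).

With probability at least 1−n⁻⁵, the graph L has maximum degree O(log n). Indeed, suppose v has ℓ edges in L. Then some copy x of v stayed free throughout (θ,2θ] with d(x)≥ℓr₀/K. This has probability at most $Ke^{-\ell r_0\theta/K}$.

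Let Z_v be the number of copies of v matched by M, plus w(e) if v is an endpoint of some e∈N. Then 0≤Z_v≤K and EΣZ_v=2KV.

To compute Z_v, inspect the ball of radius O(log\* n) around v in L′, together with its neighbors in L. If v was deleted, inspect only v. Each ball has $D^{O(\log^*n)}=O(\log n)$ vertices. So when the degree bound holds, each vertex is inspected for only O(log² n) choices of v.

Let n′ be the number of vertices we kept. A *sample* is Z_v for a uniform vertex v and fresh clocks. Restricted to the event that the degree bound holds, a sample has expected charge Õ(λB/n′).

**List queries.** Here μ≥B/(4Δ), so a sample has mean Ω(B/(Δn′)). By Chebyshev's inequality, O(Δn′/B) samples estimate V within a factor 1±ξ with probability 0.9. Their expected charge is Õ(λΔ). Divide the estimate by (1+ξ)². By (10), the result is at most μ and at least

$$\Big(\frac12+\frac1{3K^2}-5\xi\Big)\mu\ \ge\ \Big(\frac12+\varepsilon\Big)\mu.$$

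**Pair queries.** Here O(log² n) samples estimate V within ±n/(2 log n) with probability 0.9. Their expected charge is Õ(λn). Subtract n/(2 log n) and divide by 1+ξ.

In both cases, stop if the running time exceeds a large constant times its bound. By Markov's inequality, the success probability remains at least 2/3. Since $\lambda=\Delta^{O(\varepsilon)}$, Theorem 2 follows. ∎
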